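\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}

\title[Analyticity in time for non-local nonlinear diffusion]{Analyticity in time and boundary regularity for\\ non-local porous medium and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for $\partial_tu+(-\Delta)^su^m=0$, with any $m>0$, $m\neq1$, and its analogue for rough kernels. We prove that in every bounded open set, bounded non-negative solutions are real analytic in time, uniformly up to the boundary, until they vanish. The best previous result was $C^{1,\alpha}$ regularity in time in the interior, for $m>1$.

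The main step is a boundary Harnack inequality for the quotient of a solution at two different times. It needs no regularity of the domain or of the kernel.

We deduce the optimal regularity of $u^m/d^s$ in smooth domains, and convergence in relative error at the extinction time in the subcritical fast diffusion range.
\end{abstract}

\maketitle

\section{Introduction}

Given a bounded open set $\Omega\subset\R^n$ and exponents $s\in(0,1)$, $m>0$, $m\ne1$, the Dirichlet problem for nonlinear fractional diffusion is
\begin{equation}\label{eq:problem}
\left\{\begin{array}{rcll}
\partial_tu+(-\Delta)^su^m&=&0&\text{in }\Omega\times(0,\infty)\\
u&=&0&\text{in }\Omega^c\times(0,\infty)\\
u(\cdot,0)&=&u_0\geq0&\text{in }\Omega.
\end{array}\right.
\end{equation}
One speaks of the porous medium equation if $m>1$ and of fast diffusion if $m<1$. In the second case solutions vanish after a finite time. The equation is degenerate or singular at $\partial\Omega$, and one would like to know how regular the solutions are there and how they decay.

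For the Laplacian in smooth domains both questions have good answers. In the subcritical fast diffusion range, Berryman and Holland \cite{BH80} showed that rescaled solutions approach separable ones. Convergence of the whole orbit was proved in \cite{FS00}, and convergence in relative error in \cite{BGV12}. Smoothness in time up to the boundary, with optimal regularity in space, is due to Jin and Xiong \cite{JX23} for fast diffusion, and to Jin, Ros-Oton and Xiong \cite{JRX24} for the porous medium equation after a waiting time.

The picture is far less complete for $s<1$. In the whole space positive solutions are smooth \cite{VPQR17}. In bounded domains, existence and a priori bounds can be found in \cite{BV15,BII23}, and convergence to asymptotic profiles in the energy space in \cite{AS24}. The closest work to ours is by Bonforte, Figalli and Ros-Oton \cite{BFR17}, see also \cite{BFV18}. For $m>1$ and $C^{1,1}$ domains they proved that $u^m$ is comparable to $d^s$, where $d$ is the distance to $\Omega^c$. They also proved that $u$ is $C^{s/m}_x$ up to the boundary, and that in the interior it is $C^\infty$ in $x$ and $C^{1,\alpha}$ in $t$.

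Higher regularity in time was left open, even in the interior. The difficulty is non-local: equations of this kind do not regularise locally in time, not even linear ones \cite{CD14}. To gain time derivatives at one point one needs time regularity at all points, and hence at the boundary. To our knowledge the following question has remained unanswered:
\[
\textit{Are solutions of \eqref{eq:problem} $C^\infty$ in time, and is this true up to the boundary?}
\]

We answer it affirmatively, for all $m$ and all $\Omega$. We allow $(-\Delta)^s$ in \eqref{eq:problem} to be replaced by any operator
\begin{equation}\label{eq:L}
\begin{gathered}
Lz(x)=p.v.\int_{\R^n}(z(x)-z(y))K(x-y)\,dy,\\
\lambda|y|^{-n-2s}\le K(y)=K(-y)\le\Lambda|y|^{-n-2s},
\end{gathered}
\end{equation}
with $K$ measurable and $0<\lambda\le\Lambda$. The role of $d^s$ is played by the torsion function $\Phi$, defined by $L\Phi=1$ in $\Omega$ and $\Phi=0$ in $\Omega^c$. In $C^{1,\alpha}$ domains $\Phi$ is comparable to $d^s$, see \cite[Theorem 1.1]{RW24}. Solutions are defined in Section \ref{sec:notation}.

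\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$ be any bounded open set, let $L$ be as in \eqref{eq:L}, and let $m>0$, $m\neq1$. Let $u$ be the solution of \eqref{eq:problem} for the operator $L$, with $0\le u_0\in L^\infty(\Omega)$, $u_0\not\equiv0$. Set $T=\sup\{t:u(\cdot,t)\not\equiv0\}$.

Then $t\mapsto u^m(\cdot,t)/\Phi$ is real analytic from $(0,T)$ to $L^\infty(\Omega)$. Moreover, for every compact $J\subset(0,T)$ there is $C$ such that for all $k\geq1$
\[
C^{-1}\Phi\le u^m\le C\Phi\qquad\text{and}\qquad|\partial_t^ku|\le C^kk!\,u\qquad\text{in }\Omega\times J.
\]
\end{theorem}

For $m>1$ we have $T=\infty$, and there is no waiting time.

Our starting point is the method used by Kukuljan \cite{K23} for parabolic non-local obstacle problems, which goes back to \cite{DS15,AR20}. There one compares a solution with another solution rather than with $d^s$. One proves a boundary Harnack inequality for their quotient, and feeds it back into the nonlinear problem. In \cite{K23} the two solutions are partial derivatives. Here they are $u$ and its translate in time, and their quotient measures the oscillation of the diffusion coefficient $u^{m-1}$. From now on $p=1/m$.

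\begin{theorem}\label{thm:harnack}
Let $\Omega$, $L$, $m$ be as in Theorem \ref{thm:main}, and let $\theta\in(0,1)$. Assume that
\[
\partial_tV^p+LV=f\quad\text{in }\Omega\times[-\theta,0],\qquad|f|\le\theta^{-1}\Phi^p,\qquad\theta\Phi\le V\le\theta^{-1}\Phi.
\]
Assume also that either $\partial_tV\geq-V/\theta$ in $\Omega\times[-\theta,0]$, or $\partial_tV\le V/\theta$ in $\Omega\times[-\theta,0]$.

Then
\[
\left\|\frac{V(\cdot,-t)}{V(\cdot,0)}-1\right\|_{L^\infty(\Omega)}\le\omega_\theta(t),\qquad t\in[0,\theta],
\]
where $\omega_\theta(t)\to0$ as $t\downarrow0$, and $\omega_\theta$ depends only on $\theta,n,s,\lambda,\Lambda,m$ and $\Omega$.
\end{theorem}

The boundary Harnack inequalities of \cite{K23} rest on blow-ups and on a Liouville theorem in a half-space; see \cite{FRS23} for another parabolic version. An arbitrary open set has no tangent half-space, so we argue differently. We improve the oscillation of $V$ in time only, by comparing $V$ with its own time average. This average replaces the second solution in the expansions of \cite{K23}. The barrier is adapted from the elliptic boundary Harnack principle of Ros-Oton and Serra \cite{RS19}; for the fractional Laplacian in arbitrary open sets see also \cite{BKK08}. Once the coefficient is continuous, Theorem \ref{thm:main} follows from Lamberton's maximal regularity theorem \cite{L87} and Angenent's parameter trick \cite{A90}.

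\begin{remark}
In \cite{K23} the bootstrap stops because the solution has limited time regularity far from the point under study. That does not happen here, because Theorem \ref{thm:harnack} holds at all points of $\Omega$ at once.
\end{remark}

Theorem \ref{thm:main} turns regularity in space into an elliptic question, and we obtain the sharp exponent. In smooth domains we take $d\in C^\infty(\overline\Omega)$, positive in $\Omega$, zero in $\Omega^c$, and equal to the distance to $\Omega^c$ near $\partial\Omega$.

\begin{theorem}\label{thm:space}
Let $u$ be as in Theorem \ref{thm:main}, with $K$ homogeneous and $C^\infty$ on the unit sphere. Then $u\in C^\infty(\Omega\times(0,T))$.

If in addition $\partial\Omega$ is $C^\infty$, then for all $k\geq0$ and $\beta<s+s/m$
\[
\partial_t^ku^m/d^s\in C^\beta(\overline\Omega),\qquad\text{locally uniformly in }t\in(0,T).
\]
One can take $\beta=s+s/m$ if none of $s/m$, $s/m+s$, $s/m+2s$ is an integer, and any $\beta$ if $s/m\in\N$. If $s/m\notin\N$ and $m>\frac{n-2s}{n+2s}$, then for all $t$ outside a discrete subset of $(0,T)$ the function $u^m(\cdot,t)/d^s$ is not in $C^\beta(\overline\Omega)$ for any $\beta>s+s/m$.
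\end{theorem}

Finally, we describe the extinction in relative error, again with no assumption on the domain.

\begin{theorem}\label{thm:ext}
Let $u$ be as in Theorem \ref{thm:main}, with $\frac{n-2s}{n+2s}<m<1$. Then $T<\infty$, and there is a solution $S$ of $LS=\frac1{1-m}S^{1/m}$ in $\Omega$, comparable to $\Phi$, such that
\[
\lim_{t\uparrow T}\left\|\frac{u^m(\cdot,t)}{(T-t)^{m/(1-m)}S}-1\right\|_{L^\infty(\Omega)}=0.
\]
\end{theorem}

\subsection{Organisation of the paper}
Section \ref{sec:notation} fixes the notation. Section \ref{sec:harnack} contains the two-sided bounds and the proof of Theorem \ref{thm:harnack}. Theorems \ref{thm:main} and \ref{thm:space} are proved in Section \ref{sec:reg}, and Theorem \ref{thm:ext} in Section \ref{sec:ext}. The estimates on $\Phi$ used along the way are proved in Section \ref{sec:torsion}, which does not depend on Sections \ref{sec:harnack}--\ref{sec:ext}. The appendix collects the basic properties of solutions and two auxiliary lemmas.

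\section{Notation and basic definitions}\label{sec:notation}

We write $v=u^m$, so that $\partial_tv^p+Lv=0$, and $R_0=\operatorname{diam}\Omega$. Functions on $\Omega$ are extended by zero, and inequalities between functions hold almost everywhere. The constants $c,C>0$ may always depend on $n,s,\lambda,\Lambda,m,\Omega$. We set
\begin{gather*}
\E(z,\varphi)=\frac12\iint(z(x)-z(y))(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy,\\
H=\{z\in H^s(\R^n):z=0\text{ a.e. in }\Omega^c\}.
\end{gather*}
The Sobolev and Rellich theorems hold in $H$, with the norm $\E(z,z)^{1/2}$. If $z_1,z_2\geq0$ have finite energy and $z_1z_2=0$, then
\begin{equation}\label{eq:disjoint}
\E(z_1,z_2)=-\iint z_1(x)z_2(y)K(x-y)\,dx\,dy\le0.
\end{equation}
In particular $\E(z,z_+)\geq\E(z_+,z_+)$, which gives the maximum principle in $H$. For $f\in L^2(\Omega)$ we define $Gf\in H$ by $\E(Gf,\varphi)=\int f\varphi$ for all $\varphi\in H$. Thus $G$ preserves order and $\Phi=G1$.

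\begin{definition}\label{def:solution}
A \emph{solution} of \eqref{eq:problem} is a bounded function $u\geq0$ with $u\in C([0,\infty);L^1(\Omega))$, $u(0)=u_0$ and $v=u^m\in L^2_{loc}([0,\infty);H)$, such that
\begin{equation}\label{eq:integrated}
\int_{t_1}^{t_2}v(t)\,dt=G\big(u(t_1)-u(t_2)\big),\qquad0\le t_1<t_2.
\end{equation}
\end{definition}

This is the usual energy solution. Its existence, uniqueness and first properties are in Lemma \ref{lem:existence}.

\begin{definition}\label{def:strong}
Let $I$ be a compact interval. We write $\partial_tU+LW\geq f$ in $\Omega\times I$ if $U\in W^{1,1}(I;L^1(\Omega))$, $W\in L^2(I;H)$, $f$ is bounded, and for a.e. $t\in I$
\[
\int\partial_tU\,\varphi+\E(W,\varphi)\geq\int f\varphi\qquad\text{for all bounded }\varphi\in H,\ \varphi\geq0.
\]
Equations are understood in the same way.
\end{definition}

Given $x_0\in\Omega$ and $r>0$, we write $B_r=B_r(x_0)$ and
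\[
k_r(y)=(r+|y-x_0|)^{-n-2s},\qquad M_r=\int\Phi k_r,\qquad\tau_r=\frac{(r^{2s}M_r)^p}{M_r}.
\]
The number $\tau_r$ is the time scale of the equation in $B_r$. In a smooth domain, at distance $r$ from the boundary, it is of order $r^{s(p+1)}$.

\section{Boundary Harnack in arbitrary open sets}\label{sec:harnack}

We first show that $v$ is comparable to $\Phi$, and then we study the oscillation of the quotient. We use Proposition \ref{prop:torsion} throughout.

\subsection{Two-sided bounds}
For $m>1$ and $C^{1,1}$ domains the next result is contained in \cite{BFR17}. The use of \eqref{eq:integrated} for the upper bound comes from \cite{BV15}.

\begin{proposition}\label{prop:ghp}
Let $u$ be as in Theorem \ref{thm:main}. Then $v(t)\le Ct^{-1}\|u_0\|_{L^\infty}\Phi$ for all $t>0$. For every compact $J\subset(0,T)$ there is $c_J>0$ with $v\geq c_J\Phi$ in $\Omega\times J$.
\end{proposition}

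We need a comparison principle that keeps track of the positive contribution of the non-local term.

\begin{lemma}\label{lem:comparison}
Let $I=[t_1,t_2]$ and let $\partial_tU+LW\geq f$ in $\Omega\times I$. Let $\psi\in L^2(I;H)$ and $\hat U\in W^{1,1}(I;L^1(\Omega))$ satisfy $\{\hat U>U\}=\{\psi>W\}$ and $\hat U(t_1)\le U(t_1)$. Let $g$ be a constant with $\E(\psi(t),\varphi)\le g\int\varphi$ for all $t$ and all $0\le\varphi\in H$. Assume that
\begin{equation}\label{eq:gain}
\partial_t\hat U(x,t)+g-f(x,t)\le\int(W-\psi)_+(y,t)K(x-y)\,dy\qquad\text{on }\{\psi>W\}.
\end{equation}
Then $\psi\le W$ in $\Omega\times I$.
\end{lemma}

\begin{proof}
Fix a time at which Definition \ref{def:strong} applies. Let $z=\psi-W$ and $\varphi_\delta=\min\{1,z_+/\delta\}\in H$. Since $\E(z_+,\varphi_\delta)\geq0$, the identity \eqref{eq:disjoint} gives
\[
\E(z,\varphi_\delta)\geq\iint\varphi_\delta(x)z_-(y)K(x-y)\,dx\,dy.
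\]
Hence by \eqref{eq:gain}
\[
\int\partial_t(\hat U-U)\varphi_\delta\le\int(\partial_t\hat U+g-f)\varphi_\delta-\E(z,\varphi_\delta)\le0.
\]
Letting $\delta\downarrow0$ we get $\frac d{dt}\int(\hat U-U)_+\le0$ for a.e. $t$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:lower}
Let $V\geq0$ satisfy $\partial_tV^p+LV\geq0$ in $\Omega\times[t_1,t_2]$, and assume $\int V(t)\,dx\geq\kappa>0$ for $t\in[t_1,t_2]$. Then $V\geq(c_0(t-t_1))^m\Phi$, where $c_0>0$ depends also on $\kappa$ and $t_2-t_1$.
\end{corollary}

\begin{proof}
Take $\psi=(c_0(t-t_1))^m\Phi$, $\hat U=\psi^p$ and $g=(c_0(t_2-t_1))^m$. The left-hand side of \eqref{eq:gain} is at most $c_0\|\Phi\|_{L^\infty}^p+g$. The right-hand side is at least $\lambda R_0^{-n-2s}(\kappa-g\int\Phi)$. So Lemma \ref{lem:comparison} applies for small $c_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ghp}]
By Lemma \ref{lem:existence}(b), $v(t)\le Cv(t')$ for $t'\in[t,2t]$ if $m>1$, and for $t'\in[t/2,t]$ if $m<1$. We average in $t'$ and use \eqref{eq:integrated}. For $m>1$ we get $v(t)\le Ct^{-1}Gu(t)$, and for $m<1$
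\begin{equation}\label{eq:upper}
v(t)\le Ch^{-1}Gu(t-h),\qquad0<h\le t/2.
\end{equation}
The upper bound follows, because $Gu\le\|u_0\|_{L^\infty}\Phi$.

By uniqueness, $u(t)\not\equiv0$ for every $t<T$. Thus $t\mapsto\int v(t)\,dx$ is continuous and positive on $(0,T)$, and Corollary \ref{cor:lower} gives the lower bound.
\end{proof}

\subsection{Oscillation of the quotient in time}
In this subsection $V$ is as in Theorem \ref{thm:harnack}, and constants may depend on $\theta$. Choose $\sigma\in\{1,-1\}$ with $\sigma\partial_tV\geq-V/\theta$, and set
\[
\tilde V(x,t')=e^{\sigma t/\theta}V(x,t),\qquad t'=\int_0^te^{\sigma(p-1)\xi/\theta}\,d\xi.
\]
Then $\partial_{t'}\tilde V^p+L\tilde V=e^{\sigma t/\theta}(f+\sigma p\theta^{-1}V^p)$, and $\sigma\tilde V$ is non-decreasing in $t'$. The function $\tilde V$ satisfies the hypotheses of the theorem with a smaller $\theta$, and the conclusion for $\tilde V$ implies the one for $V$. We may therefore assume that
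\begin{equation}\label{eq:monotone}
\sigma V\text{ is non-decreasing in }t.
\end{equation}

The first lemma says that the average of $V$ seen from $B_r$ changes little over times much shorter than $\tau_r$. Close to the boundary $V$ may change faster, but there it carries little mass.

\begin{lemma}\label{lem:slow}
Let $x_0\in\Omega$, $0<r\le R_0$ and $-\theta\le t'<t\le0$. Then
\[
\int|V(t)-V(t')|\,k_r\le C\left(\frac{t-t'}{\tau_r}\right)^{\frac1{p+1}}M_r.
\]
\end{lemma}

\begin{proof}
Write $h=t-t'$ and $z=|V(t)-V(t')|\le\Phi/\theta$. Let $r\le\rho\le2R_0$, and let $\Psi_\rho$ be given by Proposition \ref{prop:torsion}(b). We apply \eqref{eq:Psi} with $Y=V$ and with $Y=\theta^{-1}\Phi-V$. Since $\E(\Phi,\Psi_\rho)\geq0$ and $M_\rho\le M_r$, we get
\[
|\E(V,\Psi_\rho)|\le CM_r\int_{B_{2\rho}}\Phi.
\]
The same bound holds for $|\int f\Psi_\rho|$, because $|f|\le C$ and $M_r\geq c$. By \eqref{eq:monotone} the function $V^p(t)-V^p(t')$ has one sign, and its modulus is at least $c\Phi^{p-1}z$. Testing the equation with $\Psi_\rho$ and integrating in time therefore gives
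\begin{equation}\label{eq:onescale}
\int_{B_\rho}\Phi^pz\le ChM_r\int_{B_{2\rho}}\Phi.
\end{equation}
Let $\rho_j=2^jr$ for $0\le j\le j_0$, where $j_0$ is the first index with $\rho_{j_0}\geq R_0$. In $\Omega$ we have
\[
ck_r\le\sum_j\rho_j^{-n-2s}\chi_{B_{\rho_j}}\le\sum_j\rho_j^{-n-2s}\chi_{B_{2\rho_j}}\le Ck_r.
\]
Summing \eqref{eq:onescale} with these weights yields $\int\Phi^pz\,k_r\le ChM_r^2$.

Given $\varepsilon>0$, we split $\Omega$ according to whether or not $\Phi>\varepsilon r^{2s}M_r$. Since $\int k_r=Cr^{-2s}$,
\[
\int z\,k_r\le\frac{ChM_r^2}{(\varepsilon r^{2s}M_r)^p}+C\varepsilon M_r=C\left(\varepsilon^{-p}\frac h{\tau_r}+\varepsilon\right)M_r.
\]
We conclude by taking $\varepsilon=(h/\tau_r)^{1/(p+1)}$.
\end{proof}

Next we turn a lower bound for the average into a pointwise bound that holds up to the boundary.

\begin{lemma}\label{lem:growth}
Let $b(x,\xi)$ be measurable in $x$ and $C^1$ in $\xi\in\R$, with $b(\cdot,0)$ bounded and $0<\partial_\xi b\le\Theta$. There is $c_1\in(0,1)$, depending also on $\Theta$, for which the following holds.

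Let $x_0\in\Omega$, $0<r\le R_0$, $\kappa,\delta\in(0,1)$ and $I=[-\delta\tau_r,0]$. Assume that $W\geq0$ satisfies
\[
\partial_t\big(\Phi^pb(x,W/\Phi)\big)+LW\geq-c_1\kappa\frac{\Phi^p}{\tau_r}\quad\text{in }\Omega\times I,\qquad\int W(t)k_r\geq\kappa M_r\quad\text{for }t\in I.
\]
Then $W\geq\frac12c_1\kappa\delta\,\Phi$ in $B_r\times[-\delta\tau_r/2,0]$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:comparison} with
\[
\psi=c_1\kappa(\delta+t/\tau_r)\Psi_r,\qquad\hat U=\Phi^pb(x,\psi/\Phi),\qquad g=Cc_1\kappa M_r.
\]
This value of $g$ is admissible by \eqref{eq:Psi}. We have $0\le\psi\le c_1\kappa\Phi$, and $\psi=0$ at the initial time. The set $\{\psi>W\}$ lies in $B_{2r}\times I$, where $\Phi^p\le C\tau_rM_r$ by \eqref{eq:carleson}. Since $\partial_t\hat U\le\Theta c_1\kappa\Phi^p/\tau_r$, the left-hand side of \eqref{eq:gain} is at most $C(1+\Theta)c_1\kappa M_r$ there.

For $x\in B_{2r}$ we have $K(x-y)\geq\lambda2^{-n-2s}k_r(y)$. So the right-hand side of \eqref{eq:gain} is at least $\lambda2^{-n-2s}(1-c_1)\kappa M_r$. For small $c_1$ we obtain $W\geq\psi$. This is the claim, because $\Psi_r=\Phi$ in $B_r$.
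\end{proof}

The two lemmas together give the boundary Harnack inequality.

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Set
\[
\omega(\tau)=\left\|\frac{V(0)-V(-\tau)}\Phi\right\|_{L^\infty(\Omega)}.
\]
This quantity is at most $1/\theta$, and it is non-decreasing by \eqref{eq:monotone}. Let $\tau_*$ be as in Proposition \ref{prop:torsion}(c), and fix $\omega_0\in(0,1)$. We claim that there are $\delta_0,\eta\in(0,1)$, depending also on $\omega_0$ but not on $V$, such that
\begin{equation}\label{eq:claim}
\tau\le\min\{\theta,\tau_*\}\ \text{ and }\ \omega(\tau)\geq\omega_0\quad\Longrightarrow\quad\omega(\delta_0\tau)\le\omega(\tau)-\eta.
\end{equation}
After a bounded number of iterations of \eqref{eq:claim} the function $\omega$ falls below $\omega_0$. Since $V(0)\geq\theta\Phi$, this proves the theorem.

Fix $\tau$ as in \eqref{eq:claim} and write $\omega=\omega(\tau)$. Define
\[
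\bar V=\frac2\tau\int_{-\tau}^{-\tau/2}V(t)\,dt,\qquad W_1=\sigma(V-\bar V),\qquad W_2=\omega\Phi-W_1.
\]
By \eqref{eq:monotone} we have $0\le W_i\le\omega\Phi$ in $\Omega\times[-\tau/2,0]$. Integrating the equation in time we find $L\bar V=\bar f$ in $\Omega$, with $|\bar f|\le C\Phi^p/\tau$. Since $L\Phi=1\geq0$, it follows that
\begin{equation}\label{eq:Wi}
\partial_t(\sigma V^p)+LW_1\geq-C_2\frac{\Phi^p}\tau,\qquad\partial_t(-\sigma V^p)+LW_2\geq-C_2\frac{\Phi^p}\tau.
\end{equation}
Take $\beta\in C^1(\R)$ with $\beta(\xi)=\xi^p$ on $[\theta,1/\theta]$ and $0<\beta'\le C$. Set
\[
b_1(x,\xi)=\sigma\beta\big(\bar V(x)/\Phi(x)+\sigma\xi\big),\qquad b_2(x,\xi)=-b_1(x,\omega-\xi).
\]
Then $\sigma V^p=\Phi^pb_1(x,W_1/\Phi)$ and $-\sigma V^p=\Phi^pb_2(x,W_2/\Phi)$. Both $b_i$ are admissible in Lemma \ref{lem:growth}, and we let $c_1$ be the corresponding constant.

Put $\kappa=\omega_0/4$ and $\varepsilon=\min\{1/2,c_1\kappa/C_2\}$. Choose $\delta\in(0,1)$ with $C\delta^{1/(p+1)}\le\kappa$, where $C$ is the constant of Lemma \ref{lem:slow}. Let $x_0\in\Omega$ be arbitrary. By Proposition \ref{prop:torsion}(c) there is $r\in(0,R_0]$ with $\tau_r=\varepsilon\tau$.

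Since $\int(W_1+W_2)k_r=\omega M_r\geq4\kappa M_r$, there is $i\in\{1,2\}$ with $\int W_i(0)k_r\geq2\kappa M_r$. Lemma \ref{lem:slow} gives
\[
\int W_i(t)k_r\geq\kappa M_r\qquad\text{for }t\in[-\delta\tau_r,0]\subset[-\tau/2,0].
\]
By \eqref{eq:Wi} and the choice of $\varepsilon$, Lemma \ref{lem:growth} applies to $W_i$. With $\eta=c_1\kappa\delta/2$ and $\delta_0=\delta\varepsilon/2$ we get
\[
\eta\Phi\le W_i\le\omega\Phi\qquad\text{in }B_r(x_0)\times[-\delta_0\tau,0].
\]
As $V$ and $W_i$ have the same time increments up to sign, $|V(0)-V(-\delta_0\tau)|\le(\omega-\eta)\Phi$ in $B_r(x_0)$. The radius depends on $x_0$, but $\delta_0$ and $\eta$ do not. Countably many such balls cover $\Omega$, and \eqref{eq:claim} follows.
\end{proof}

\section{Regularity of solutions in time and space}\label{sec:reg}

\subsection{Analyticity in time}
We now write the equation for the quotient $q=v/\Phi$. Let $d\mu=\Phi^{p+1}dx$ on $\Omega$, and
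\[
\Q(y_1,y_2)=\E(\Phi y_1,\Phi y_2),\qquad y_1,y_2\in\Phi^{-1}H.
\]
By Proposition \ref{prop:torsion}(d), $\Q$ is a closed, densely defined Dirichlet form on $L^2(\mu)$. It satisfies $\|y\|_{L^{\ell_0}(\mu)}^2\le C\Q(y,y)$ for some $\ell_0>2$. This inequality and Rellich's theorem show that its domain is compactly embedded in $L^2(\mu)$. Let $A$ be the associated self-adjoint operator, so that $Ay=\Phi^{-p}L(\Phi y)$.

For an interval $I=(t_1,t_2)$ and $\ell\geq2$ we define $X_\ell=L^\ell(I;L^\ell(\mu))$ and
\[
E_\ell=\{y\in W^{1,\ell}(I;L^\ell(\mu)):\ y(t_1)=0,\ y(t)\in\Dom(A)\text{ for a.e. }t,\ Ay\in X_\ell\}.
\]
The norm of $E_\ell$ is $\|y'\|_{X_\ell}+\|Ay\|_{X_\ell}$. Set $\gamma=1-2/\ell_0$, and fix $\ell>1+1/\gamma$.

\begin{lemma}\label{lem:linear}
Let $a_0\in L^\infty(\Omega)$ with $\inf a_0>0$. There are $\varepsilon_0,C>0$, depending also on $a_0$ but not on $I$, such that the following holds when $|I|\le1$ and $\|a-a_0\|_{L^\infty(\Omega\times I)}\le\varepsilon_0$.

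The map $y\mapsto ay'+Ay$ is an isomorphism from $E_j$ to $X_j$ for $j\in\{2,\ell\}$, and its inverse has norm at most $C$. Moreover,
\begin{equation}\label{eq:embedding}
\sup_{t\in I}\|y(t)\|_{L^\infty(\Omega)}\le C\|y\|_{E_\ell}.
\end{equation}
\end{lemma}

\begin{proof}
The form $\Q$ is also a Dirichlet form on $L^2(a_0\mu)$, with operator $A_0=a_0^{-1}A$. For $a=a_0$ the first claim is Lemma \ref{lem:semigroup}(b). The general case follows by a Neumann series, since $\|(a-a_0)y'\|_{X_j}\le\varepsilon_0\|y\|_{E_j}$.

If $y\in E_\ell$ and $g=y'+A_0y$, then Duhamel's formula and Lemma \ref{lem:semigroup}(a) give
\[
\|y(t)\|_{L^\infty}\le C\int_{t_1}^t(t-t')^{-\frac1{\gamma\ell}}\|g(t')\|_{L^\ell(\mu)}\,dt'\le C\|g\|_{X_\ell}.
\]
In the last step we used H\"older's inequality and $\gamma(\ell-1)>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds on $v/\Phi$ are in Proposition \ref{prop:ghp}. By them and Lemma \ref{lem:existence}(b), Theorem \ref{thm:harnack} applies to $v$ near every time in $(0,T)$, with a locally uniform $\theta$. Hence $q$ and $a=pq^{p-1}$ are continuous from $(0,T)$ to $L^\infty(\Omega)$.

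Since $u^{(m+1)/2}=\Phi^{(p+1)/2}q^{(p+1)/2}$, Lemma \ref{lem:existence}(c) gives $q\in W^{1,2}_{loc}((0,T);L^2(\mu))$. The equation then says that for a.e. $t$
\[
q(t)\in\Dom(A),\qquad aq'+Aq=0.
\]

Fix $t_0\in(0,T)$ and put $a_0=a(t_0)$. By continuity, Lemma \ref{lem:linear} applies in every sufficiently small interval $I=(t_1,t_2)$ containing $t_0$. Let $\zeta(t)$ be smooth, equal to $0$ near $t_1$ and to $1$ near $t_0$. Then $y=\zeta q$ belongs to $E_2$, and $ay'+Ay=a\zeta'q\in X_\ell$. This problem has a solution in $E_\ell\subset E_2$ and only one solution in $E_2$. Therefore $y\in E_\ell$. After shrinking $I$ we have $q',Aq\in X_\ell$.

Consider now, in a neighbourhood of $(0,0)\in\R\times E_\ell$, the map
\[
F(\xi,y)=p(q+y)^{p-1}(q'+y')+(1+\xi)(Aq+Ay)\in X_\ell.
\]
It is real analytic, thanks to \eqref{eq:embedding} and the lower bound on $q$. We have $F(0,0)=0$ and
\[
D_yF(0,0)y=ay'+Ay+p(p-1)q^{p-2}q'y.
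\]
By \eqref{eq:embedding} the last term has norm at most $C\|q'\|_{X_\ell}\|y\|_{E_\ell}$, with $C$ independent of $I$. Shrinking $I$ once more makes $\|q'\|_{X_\ell}$ small, and then $D_yF(0,0)$ is an isomorphism. The analytic implicit function theorem gives an analytic curve $\xi\mapsto y_\xi\in E_\ell$ with $y_0=0$ and $F(\xi,y_\xi)=0$.

The function $\Phi(q+y_\xi)$ solves $\partial_tw^p+(1+\xi)Lw=0$ in $\Omega\times I$, with $w(t_1)=v(t_1)$. So does $v(t_1+(1+\xi)(t-t_1))$. They coincide by the uniqueness argument of Lemma \ref{lem:existence}. At $t=t_0$ this reads
\[
q\big(t_0+\xi(t_0-t_1)\big)=q(t_0)+y_\xi(t_0).
\]
By \eqref{eq:embedding} the right-hand side is analytic in $\xi$ with values in $L^\infty(\Omega)$. Hence $q$ is analytic, and so is $q^p=u/\Phi^p$. The Cauchy estimates give $|\partial_t^ku|\le C^{k+1}k!\,\Phi^p$ in $\Omega\times J$. Since $\Phi^p\le Cu$ there, the proof is complete.
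\end{proof}

Differentiating \eqref{eq:integrated}, we see that $v$ is also analytic with values in $H$, and that
\begin{equation}\label{eq:elliptic}
\partial_t^kv(t)=-G\,\partial_t^{k+1}u(t),\qquad k\geq0,\quad t\in(0,T).
\end{equation}

\subsection{Optimal regularity in space}
Let $K$ be homogeneous and smooth on the sphere. We use the following elliptic results for $z=Gf$, with $f$ bounded.
\begin{enumerate}
\item[(E1)] We have $z\in C^\alpha_{loc}(\Omega)$ for $\alpha<2s$. If $f\in C^\alpha_{loc}(\Omega)$ and $\alpha,\alpha+2s\notin\N$, then $z\in C^{\alpha+2s}_{loc}(\Omega)$. Both statements come with estimates, see \cite[Section 2.4]{FR24}.
\item[(E2)] Let $\partial\Omega$ be smooth. Then $\|z/d^s\|_{C^\alpha(\overline\Omega)}\le C\|f\|_{L^\infty}$ for $\alpha<s$, see \cite{RS16}. If $\alpha>0$ and $\alpha,\alpha+s,\alpha+2s\notin\N$, then $\|z/d^s\|_{C^{\alpha+s}(\overline\Omega)}\le C\|f\|_{C^\alpha(\overline\Omega)}$, see \cite{G15,AR20}.
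\item[(E3)] Let $\partial\Omega$ be smooth. Then $L(Pd^s)\in C^\infty(\overline\Omega)$ for every polynomial $P$, see \cite{G15,AR20}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:space}]
All bounds below are locally uniform in $t$. By \eqref{eq:elliptic} and (E1), every $\partial_t^kv$ is locally H\"older continuous. Suppose that all of them are in $C^\alpha_{loc}(\Omega)$. As $v$ is positive in $\Omega$, the same holds for all $\partial_t^ku$. Then (E1) raises the exponent by any amount smaller than $2s$. Iterating, $u\in C^\infty(\Omega\times(0,T))$.

Let now $\partial\Omega$ be smooth and put $g=v/d^s$. Since $\Phi$ is comparable to $d^s$, the function $g$ is bounded below and is analytic in $t$ with values in $L^\infty(\Omega)$. By (E2), every $\partial_t^kg$ is in $C^\alpha(\overline\Omega)$ for $\alpha<s$. Suppose that all of them are in $C^\alpha(\overline\Omega)$ for some $\alpha>0$. Then
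\[
\partial_t^{k+1}u=d^{sp}\,\partial_t^{k+1}(g^p)
\]
belongs to $C^{\min\{\alpha,sp\}}(\overline\Omega)$, and to $C^\alpha(\overline\Omega)$ if $sp\in\N$. By \eqref{eq:elliptic} and (E2) we gain $s$ derivatives over this exponent, up to an arbitrarily small loss at the exceptional values. Iterating gives all the regularity claims.

It remains to prove optimality, so let $sp\notin\N$. We may assume that $0\in\partial\Omega$, with inner normal $e_n$. The function $g(0,\cdot)$ is positive and analytic. It tends to zero as $t\to T$: for $m>1$ by Proposition \ref{prop:ghp}, and for $m<1$ by Theorem \ref{thm:ext}, whose proof does not use the present theorem. Hence $\partial_tg(0,t)\neq0$ outside a discrete set of times.

Fix such a time, and suppose that $g\in C^\beta(\overline\Omega)$ with $\beta>s+sp$, $\beta\notin\N$. Let $P$ be the Taylor polynomial of $g$ at $0$, so that $|v-Pd^s|\le C|x|^{\beta+s}$ in $\R^n$. Take an integer $j\geq\beta$. Since $x_n^{sp}$ is not a polynomial, there is $\varphi\in C_c^\infty(\{x_n>0\})$, orthogonal to all polynomials of degree at most $j$, with $\int x_n^{sp}\varphi=1$. The vanishing moments give $|L\varphi(x)|\le C(1+|x|)^{-n-2s-j-1}$.

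For small $r$ the function $\varphi_r=r^{-n}\varphi(\cdot/r)$ is supported in $\Omega$. Using (E3) we obtain
\[
-\int\partial_tu\,\varphi_r=\int(v-Pd^s)L\varphi_r+\int L(Pd^s)\varphi_r=O(r^{\beta-s})+O(r^{j+1})=o(r^{sp}).
\]
On the other hand, $\int\partial_tu\,\varphi_r=r^{sp}\big(\partial_t(g^p)(0,t)+o(1)\big)$. This is a contradiction.
\end{proof}

\section{Behaviour at the extinction time}\label{sec:ext}

In this section $\frac{n-2s}{n+2s}<m<1$, and constants may depend on $u$. We first show that Theorem \ref{thm:harnack} applies uniformly up to the extinction time. Then we follow Simon's argument \cite{S83}, which was used for the local equation in \cite{FS00}.

\begin{proposition}\label{prop:uniform}
We have $T<\infty$. Let $V(\tau)=(T-t)^{-1/(p-1)}v(t)$, where $\tau=-\log(T-t)$, and let $q=V/\Phi$.

Then there is $\tau_0$ such that $c\le q\le C$ and $\E(V,V)\le C$ for $\tau\geq\tau_0$. Moreover, for every $\varepsilon>0$ there is $\varepsilon'>0$ such that for $\tau,\tau'\geq\tau_0$
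\begin{equation}\label{eq:metrics}
\|q(\tau)-q(\tau')\|_{L^2(\mu)}<\varepsilon'\quad\Longrightarrow\quad\|q(\tau)-q(\tau')\|_{L^\infty(\Omega)}<\varepsilon.
\end{equation}
\end{proposition}

\begin{proof}
By the assumption on $m$, we have $H\subset L^{\ell_*}(\Omega)$ for some $\ell_*\in(p+1,\infty)$. We start with the computation of \cite{BH80}. Let $Y=\int v^{p+1}$ and $Q=\E(v,v)Y^{-2/(p+1)}$, so that $Q\geq c$. By Theorem \ref{thm:main} and \eqref{eq:elliptic} we may differentiate in time, and we get
\begin{gather*}
Y'=-\frac{p+1}p\E(v,v),\qquad\frac d{dt}\E(v,v)=-2p\int v^{p-1}(\partial_tv)^2,\\
\E(v,v)^2=p^2\left(\int v^p\partial_tv\right)^2\le p^2Y\int v^{p-1}(\partial_tv)^2.
\end{gather*}
Hence $Q$ is non-increasing, and $(Y^{(p-1)/(p+1)})'=-\frac{p-1}pQ$. It follows that $T<\infty$, and that $Y^{(p-1)/(p+1)}$ is comparable to $T-t$ near $T$. So for large $\tau$ we have $c\le\|V\|_{L^{p+1}}\le C$ and $\E(V,V)\le C$. The function $V$ solves
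\begin{equation}\label{eq:rescaled}
\partial_\tau V^p+LV=c_pV^p,\qquad c_p=\frac p{p-1}=\frac1{1-m}.
\end{equation}

Taking $h=(e-1)(T-t)$ in \eqref{eq:upper}, we get for large $\tau$
\begin{equation}\label{eq:iteration}
V(\tau)\le CG\big(V^p(\tau-1)\big).
\end{equation}
Define $\varepsilon_1>0$ by $2\varepsilon_1=\frac2{p+1}-\frac2{\ell_*}$. Suppose that $V$ is bounded in $L^{j}(\Omega)$ for large $\tau$, where $p+1\le j<\infty$, and set $1/j'=\max\{1/j-\varepsilon_1,0\}$. Then
\[
\frac pj-\frac1{j'}\le\frac{p-1}{p+1}+\varepsilon_1<1-\frac2{\ell_*}.
\]
By Lemma \ref{lem:semigroup}(a), applied to $\E$, the operator $G$ maps $L^{j/p}$ to $L^{j'}$. So \eqref{eq:iteration} shows that $V$ is bounded in $L^{j'}$ for large $\tau$. After finitely many steps $V$ is bounded, and then \eqref{eq:iteration} gives $V\le C\Phi$. Consequently $\int V\geq c\int V^{p+1}\geq c$, and Corollary \ref{cor:lower} gives $V\geq c\Phi$.

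Lemma \ref{lem:existence}(b) implies $\partial_\tau V\le CV$ for large $\tau$. Thus Theorem \ref{thm:harnack} applies to \eqref{eq:rescaled} with a fixed $\theta$. Let $\bar q$ be the average of $q$ over $(\tau-h,\tau)$, with $h$ small. Then $\|q(\tau)-\bar q\|_{L^\infty}\le\omega(h)$, where $\omega(h)\to0$ as $h\downarrow0$, uniformly in $\tau\geq\tau_0$. Also $\|A\bar q\|_{L^\infty}\le C/h$, by \eqref{eq:rescaled}. Since $e^{-\delta A}$ is a contraction in $L^\infty$,
\[
\|q(\tau)-e^{-\delta A}q(\tau)\|_{L^\infty}\le2\omega(h)+C\delta/h.
\]
By Lemma \ref{lem:semigroup}(a) we conclude that
\[
\|q(\tau)-q(\tau')\|_{L^\infty}\le4\omega(h)+C\delta/h+C_\delta\|q(\tau)-q(\tau')\|_{L^2(\mu)}.
\]
Choosing first $h$, then $\delta$, and then $\varepsilon'$, we obtain \eqref{eq:metrics}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
We write $\|\cdot\|$ for the norm of $L^2(\mu)$, and define
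\begin{equation}\label{eq:J}
\J(y)=\frac12\Q(y,y)-\frac{c_p}{p+1}\int y^{p+1}d\mu,\qquad\J'(y)=Ay-c_py^p.
\end{equation}
By \eqref{eq:rescaled} we have $\J'(q)=-pq^{p-1}\partial_\tau q$. Thus $-\frac d{d\tau}\J(q)$ is comparable to $\|\J'(q)\|^2$, and also to $\|\J'(q)\|\,\|\partial_\tau q\|$. As $\J(q)$ is bounded below, there are $\tau_k\to\infty$ with $\|\J'(q(\tau_k))\|\to0$.

The orbit is precompact in $L^2(\mu)$, because $\Q(q,q)\le C$. By \eqref{eq:metrics}, a subsequence of $q(\tau_k)$ converges in $L^\infty$ to some $q_\infty\geq c$. Since $A$ is closed, $\J'(q_\infty)=0$ and $Aq(\tau_k)\to Aq_\infty$. Therefore $e(\tau)=\J(q(\tau))-\J(q_\infty)$ decreases to zero. If it vanishes at some time, $q$ is constant from then on and we are done. So assume $0<e\le1$.

Let $\varepsilon,\vartheta$ be given by Lemma \ref{lem:loj}. As long as $\|q-q_\infty\|_{L^\infty}<\varepsilon$, we have $e^{1-\vartheta}\le C\|\J'(q)\|$, and hence
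\begin{equation}\label{eq:length}
\|\partial_\tau q\|\le-C\frac d{d\tau}e^\vartheta.
\end{equation}
Let $\varepsilon'$ correspond to $\varepsilon/3$ in \eqref{eq:metrics}. Take $k$ so large that $\|q(\tau_k)-q_\infty\|_{L^\infty}<\varepsilon/3$ and $Ce(\tau_k)^\vartheta<\varepsilon'$. While \eqref{eq:length} holds, we have $\|q(\tau)-q(\tau_k)\|<\varepsilon'$, and so $\|q(\tau)-q_\infty\|_{L^\infty}<2\varepsilon/3$. Since $q$ is continuous in $L^\infty$, \eqref{eq:length} holds for all $\tau\geq\tau_k$.

It follows that $q(\tau)$ converges in $L^2(\mu)$, and by \eqref{eq:metrics} it converges to $q_\infty$ in $L^\infty$. The theorem holds with $S=\Phi q_\infty$.
\end{proof}

\section{Estimates for the torsion function}\label{sec:torsion}

Here we prove the properties of $\Phi$ used above. The function $\Psi_r$ is a variant of the barrier in \cite{RS19}.

\begin{proposition}\label{prop:torsion}
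Let $\Omega$ be a bounded open set and let $L$ be as in \eqref{eq:L}. Then $\Phi$ is bounded, and it is locally bounded away from zero in $\Omega$. Moreover, the following holds for $x_0\in\Omega$ and $0<r\le2R_0$.
\begin{enumerate}
\item[(a)] We have
\begin{equation}\label{eq:carleson}
c\le M_r\le Cr^{-2s},\qquad\Phi\le Cr^{2s}M_r\quad\text{in }B_{4r}.
\end{equation}
\item[(b)] There is $\Psi_r\in H$ with $0\le\Psi_r\le\Phi$, $\Psi_r=\Phi$ in $B_r$ and $\Psi_r=0$ outside $B_{2r}$, such that
\begin{equation}\label{eq:Psi}
\E(\Psi_r,Y)\le CM_r\int_{B_{2r}}Y\qquad\text{for all }0\le Y\in H.
\end{equation}
\item[(c)] There is $\tau_*>0$, independent of $x_0$, such that $r\mapsto\tau_r$ takes on $(0,R_0]$ every value in $(0,\tau_*]$.
\item[(d)] There is $\ell_0>2$ such that for all $z\in H$, with $\hat z=\min\{z_+,\Phi\}$,
\[
\|z/\Phi\|_{L^{\ell_0}(\mu)}^2\le C\E(z,z),\qquad\E(\hat z,\hat z)\le\E(z,z).
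\]
\end{enumerate}
\end{proposition}

We begin with a form of Kato's inequality.

\begin{lemma}\label{lem:kato}
Let $\E(z,z)<\infty$, $z_+\in H$ and $M\geq0$. Assume that $\E(z,\varphi)\le M\int\varphi$ for all $0\le\varphi\in H$ that vanish on $\{z\le0\}$. Then $\E(z_+,Y)\le M\int_{\{z>0\}}Y$ for all $0\le Y\in H^s(\R^n)$.
\end{lemma}

\begin{proof}
Let $Y_\delta=\min\{Y,z_+/\delta\}\in H$ and $\zeta=Y-Y_\delta=(Y-z_+/\delta)_+$. By \eqref{eq:disjoint},
\[
\E(z_+,Y_\delta)\le\E(z,Y_\delta)\le M\int_{\{z>0\}}Y.
\]
Furthermore,
\[
\E(z_+,\zeta)=\delta\E(Y,\zeta)-\delta\E(Y-z_+/\delta,\zeta)\le\delta\big(\E(Y,\zeta)-\E(\zeta,\zeta)\big)\le\frac\delta4\E(Y,Y).
\]
We add the two inequalities and let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
The maximum principle gives $\Phi\geq0$. Comparison with small multiples of functions in $C_c^\infty(\Omega)$ gives the local lower bound. In particular $M_r\geq(3R_0)^{-n-2s}\int\Phi\geq c$.

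(a) By Lemma \ref{lem:kato}, every mollification of $\Phi$ satisfies $Lw\le1$ in all of $\R^n$. We use \cite[Theorem 5.1]{CS11}: if $w$ is bounded and continuous, $L$ is as in \eqref{eq:L}, and $Lw\le C_0$ in $B_1(0)$, then
\[
\sup_{B_{1/2}(0)}w\le C\left(C_0+\int\frac{|w(y)|}{1+|y|^{n+2s}}\,dy\right).
\]
Rescaling and removing the mollification, we get $\Phi\le Cr^{2s}(1+M_r)\le Cr^{2s}M_r$ in $B_{4r}$. The case $r=R_0$ shows that $\Phi$ is bounded, and hence $M_r\le Cr^{-2s}$.

(b) Take cut-offs $\chi_1\in C_c^\infty(B_{2r})$ and $\chi_2\in C_c^\infty(B_{4r})$ with values in $[0,1]$, such that $\chi_1=1$ in $B_r$, $\chi_2=1$ in $B_{3r}$, and $|L\chi_1|\le Cr^{-2s}$. Let $N=\sup_{B_{4r}}\Phi$ and
\[
z=\Phi\chi_2-N(1-\chi_1).
\]
Then $z\le\Phi$, $z=\Phi$ in $B_r$, and $z\le0$ outside $B_{2r}$. If $0\le\varphi\in H$ vanishes outside $B_{2r}$, then by \eqref{eq:disjoint} and \eqref{eq:carleson}
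\[
\E(z,\varphi)=\int\varphi(x)\left(1+\int(\Phi(1-\chi_2))(y)K(x-y)\,dy+NL\chi_1(x)\right)dx\le CM_r\int\varphi.
\]
By Lemma \ref{lem:kato} we can take $\Psi_r=z_+$.

(c) The function $r\mapsto\tau_r$ is continuous, and $\tau_{R_0}\geq c$ by \eqref{eq:carleson}. If $M_r\geq r^{-s}$, then $\tau_r\le C/M_r\le Cr^s$. Otherwise $\tau_r\le C(r^{2s}M_r)^p\le Cr^{sp}$. So $\tau_r\to0$ as $r\downarrow0$.

(d) Let $z\in H$ be bounded. We test the equation for $\Phi$ with $z^2/(\Phi+\varepsilon)$, and use the inequality $(a-b)(\xi^2/a-\eta^2/b)\le(\xi-\eta)^2$, valid for $a,b>0$. Letting $\varepsilon\downarrow0$ we get the Hardy inequality
\[
\int_\Omega z^2/\Phi\le\E(z,z).
\]
It extends to all $z\in H$ by truncation. Fix $\ell_*>2$ with $H\subset L^{\ell_*}$, and put $\ell_0=2\vartheta+\ell_*(1-\vartheta)$. For $\vartheta<1$ close to $1$ we have $p+1-\ell_0\geq-\vartheta$, because $p>0$. Then by H\"older's inequality
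\[
\int_\Omega|z|^{\ell_0}\Phi^{p+1-\ell_0}\le C\int_\Omega(z^2/\Phi)^\vartheta|z|^{\ell_*(1-\vartheta)}\le C\E(z,z)^{\ell_0/2}.
\]
For the last claim we may assume $z\geq0$, since $\E(z_+,z_+)\le\E(z,z)$. With $\zeta=(z-\Phi)_+$ we have $\hat z=z-\zeta$, and
\[
\E(z,z)-\E(\hat z,\hat z)=2\E(z-\Phi,\zeta)+2\int\zeta-\E(\zeta,\zeta)\geq\E(\zeta,\zeta)\geq0.\qedhere
\]
\end{proof}

\appendix
\section{Auxiliary lemmas}

The first lemma is well known for the fractional Laplacian, and part (b) is due to B\'enilan and Crandall \cite{BC81}. We include the proof to cover general kernels and domains.

\begin{lemma}\label{lem:existence}
For every $0\le u_0\in L^\infty(\Omega)$ there is a unique solution $u$ of \eqref{eq:problem}. It has the following properties.
\begin{enumerate}
\item[(a)] $u\le\|u_0\|_{L^\infty}$.
\item[(b)] $t^{1/(m-1)}u$ is non-decreasing in $t$ if $m>1$, and non-increasing if $m<1$.
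\item[(c)] $\partial_tu^{(m+1)/2}\in L^2_{loc}((0,\infty);L^2(\Omega))$. Moreover, $\partial_tu+Lv=0$ in the sense of Definition \ref{def:strong} on compact subintervals of $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given two solutions with the same initial value, let $Y(t)=\int_0^t(v_1-v_2)$. By \eqref{eq:integrated},
\[
\frac12\frac d{dt}\E(Y,Y)=-\int(u_1-u_2)(v_1-v_2)\le0.
\]
So $Y=0$, which proves uniqueness.

For $h>0$ and $0\le f\in L^\infty(\Omega)$, let $z$ minimise $\frac h2\E(z,z)+\int(\frac{|z|^{p+1}}{p+1}-fz)$ in $H$. By truncation, $0\le z\le\|f\|_{L^\infty}^m$. Thus $R_hf=z^p$ solves $R_hf+hL(R_hf)^m=f$. Testing the difference of two such equations with $\min\{1,(z_1-z_2)_+/\delta\}$ gives
\[
\|(R_hf_1-R_hf_2)_+\|_{L^1}\le\|(f_1-f_2)_+\|_{L^1}.
\]
Also $R_hf\to f$ in $L^1$ as $h\downarrow0$, since $H\cap L^\infty$ is dense in $L^{p+1}(\Omega)$. Let $u_k=R_h^ku_0$. By the Crandall--Liggett theorem \cite{CL71}, $u_{\lceil t/h\rceil}$ converges in $L^1(\Omega)$, locally uniformly in $t$, to a continuous curve $u$. It satisfies (a) and depends monotonically on $u_0$.

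Write $v_k=u_k^m$. Testing the $k$-th equation with $v_k$ gives $h\sum_{k\geq1}\E(v_k,v_k)\le\int u_0^{m+1}$. Testing it with $v_k-v_{k-1}$ gives, for $k\geq2$,
\begin{align*}
\frac ch\int\big(u_k^{\frac{m+1}2}-u_{k-1}^{\frac{m+1}2}\big)^2&\le\frac1h\int(u_k-u_{k-1})(v_k-v_{k-1})\\
&\le\frac12\big(\E(v_{k-1},v_{k-1})-\E(v_k,v_k)\big).
\end{align*}
In particular $\E(v_k,v_k)$ is non-increasing, and so it is at most $(kh)^{-1}\int u_0^{m+1}$. Passing to the limit, $u$ is a solution and the first part of (c) holds.

For $\kappa>1$, the solution with datum $\kappa u_0$ is $\kappa u(x,\kappa^{m-1}t)$, and it lies above $u$. This is (b).

It remains to see that $u\in W^{1,1}_{loc}((0,\infty);L^1(\Omega))$. If $m<1$, then $u$ is a Lipschitz function of $u^{(m+1)/2}$, and this is clear. If $m>1$, then for a.e. $x$ the function $t^{1/(m-1)}u(x,t)$ is continuous, non-decreasing, and locally absolutely continuous where it is positive. Hence it is locally absolutely continuous in $(0,\infty)$, with variation locally bounded uniformly in $x$. Differentiating \eqref{eq:integrated} completes the proof of (c).
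\end{proof}

\begin{lemma}\label{lem:semigroup}
Let $\nu$ be a finite Borel measure on $\Omega$. Let $A_0$ be the self-adjoint operator of a symmetric Dirichlet form $\Q_0$ on $L^2(\nu)$. Assume that $\|y\|_{L^{\ell_0}}^2\le C\Q_0(y,y)$ for some $\ell_0\in(2,\infty)$, and set $\gamma=1-2/\ell_0$.
\begin{enumerate}
\item[(a)] The operators $e^{-tA_0}$ are contractions in every $L^j(\nu)$. For $1\le j_1\le j_2\le\infty$,
\[
\|e^{-tA_0}\|_{L^{j_1}\to L^{j_2}}\le Ct^{-\frac1\gamma(\frac1{j_1}-\frac1{j_2})}.
\]
Moreover, $A_0^{-1}$ is bounded from $L^{j_1}$ to $L^{j_2}$ if $1/j_1-1/j_2<\gamma$.
\item[(b)] Let $2\le j<\infty$, $t_1\le1$ and $g\in L^j(0,t_1;L^j(\nu))$. Then the solution of $y'+A_0y=g$, $y(0)=0$, satisfies $\|y'\|+\|A_0y\|\le C\|g\|$ in the norm of $L^j(0,t_1;L^j(\nu))$, with $C$ independent of $t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The semigroup bounds are \cite[Theorems 1.3.3 and 2.4.2]{D89}, together with duality and interpolation. To bound $A_0^{-1}=\int_0^\infty e^{-tA_0}dt$, we use them with $(j_1,j_2)$ for $t\le1$ and with $(1,\infty)$ for $t\geq1$.

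Part (b) with $t_1=1$ is Lamberton's theorem \cite{L87}. It applies to every bounded analytic semigroup on $L^2$ that is contractive in all $L^j$. For $t_1<1$ we extend $g$ by zero.
\end{proof}

The last lemma is the \L ojasiewicz--Simon inequality in our setting, with the proof of \cite{S83}. As before, $\|\cdot\|$ is the norm of $L^2(\mu)$.

\begin{lemma}\label{lem:loj}
Let $p>1$ and let $\J$ be as in \eqref{eq:J}. Let $q_\infty\in\Dom(A)$ satisfy $c\le q_\infty\le C$ and $\J'(q_\infty)=0$. Then there are $\varepsilon>0$ and $\vartheta\in(0,\frac12]$ such that
\[
|\J(y)-\J(q_\infty)|\le C\big(\|\J'(y)\|^2+\|\J'(y)\|^{\frac1{1-\vartheta}}\big)
\]
for all $y\in\Dom(A)$ with $\|y-q_\infty\|_{L^\infty}<\varepsilon$.
\end{lemma}

\begin{proof}
The operator $A_1=A-pc_pq_\infty^{p-1}$ is self-adjoint with compact resolvent. Let $\Pi$ be the orthogonal projection onto its finite-dimensional kernel $Z$. Then $A_1+\Pi$ is an isomorphism from $\Dom(A)$ to $L^2(\mu)$. Applying the bounds for $A^{-1}$ in Lemma \ref{lem:semigroup}(a) finitely many times, we see that $Z\subset L^\infty$. In the same way, $A_1+\Pi$ is an isomorphism from $D_\infty=\{y\in\Dom(A):Ay\in L^\infty\}\subset L^\infty$ to $L^\infty$.

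Thus the analytic map $\mathcal N(y)=\J'(y)+\Pi(y-q_\infty)$, defined near $q_\infty\in D_\infty$, has an analytic local inverse $\Xi$. The function $\Gamma=\J\circ\Xi$ is analytic near $0\in Z$. By \L ojasiewicz's inequality in finite dimensions, $|\Gamma(\xi)-\Gamma(0)|^{1-\vartheta}\le C|\nabla\Gamma(\xi)|$ near $0$, for some $\vartheta\in(0,\frac12]$.

Given $y$ as in the statement, let $\xi=\Pi(y-q_\infty)$ and $\hat y=\Xi(\xi)$. Then
\[
\J'(y)=\mathcal N(y)-\mathcal N(\hat y)=(A_1+\Pi+w)(y-\hat y),
\]
where $w$ is a function whose $L^\infty$ norm is small with $\varepsilon$. Hence $\|y-\hat y\|+\|A(y-\hat y)\|\le C\|\J'(y)\|$. It follows that $\|\J'\|\le C\|\J'(y)\|$ on the segment from $y$ to $\hat y$. Therefore
\[
|\J(y)-\Gamma(\xi)|\le C\|\J'(y)\|^2,\qquad|\nabla\Gamma(\xi)|\le C\|\J'(\hat y)\|\le C\|\J'(y)\|.
\]
Since $\Gamma(0)=\J(q_\infty)$, the claim follows.
\end{proof}

\end{document}
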